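\documentclass[reqno]{amsart}
\usepackage[scale=0.75, centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\Leb}{\mathcal L}
\newcommand{\Haus}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\tin}{\theta_{\mathrm{in}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Lip}{Lip}

\title[The sharp threshold for autonomous anomalous dissipation]{The sharp regularity threshold for anomalous dissipation with two-dimensional autonomous velocity fields}
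\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\omega$ be a concave modulus of continuity. We prove that there is an autonomous divergence-free velocity field in $C^\omega(\T^2)$ with anomalous dissipation if and only if $\int_0^1 (r\omega(r))^{-1/2}dr<\infty$. This condition is strictly stronger than the failure of Osgood's condition. Whenever it holds, we construct a single field for which every non-constant $L^2$ datum dissipates along every sequence of vanishing diffusivities, and relaxes to its mean uniformly in the diffusivity. A Hamiltonian variant dissipates every datum that is not a steady state. We also show that, for bounded autonomous fields on $\T^2$, a uniform H\"older bound on the scalar rules out anomalous dissipation. The last two results answer two questions of Johansson and Sorella.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
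\tableofcontents

\section{Introduction}

Let $u$ be a bounded, divergence-free and time-independent velocity field on $\T^2=\R^2/\Z^2$. A passive scalar with diffusivity $\kappa>0$ evolves according to
\begin{equation}\label{ADE}\tag{ADV-DIFF}
\partial_t\theta_\kappa+u\cdot\nabla\theta_\kappa=\kappa\Delta\theta_\kappa,\qquad \theta_\kappa(0,\cdot)=\tin\in L^2(\T^2),
\end{equation}
and by time $T$ it has lost the energy
\begin{equation}\label{E}\tag{E}
\D_\kappa(\tin,T):=2\kappa\int_0^T\|\nabla\theta_\kappa(t)\|_{L^2}^2\,dt=\|\tin\|_{L^2}^2-\|\theta_\kappa(T)\|_{L^2}^2 .
\end{equation}
One speaks of anomalous dissipation when this quantity does not tend to zero with $\kappa$. For each $\alpha<1$, Johansson and Sorella \cite[Theorem 1.1]{JS} constructed a field $u=\nabla^\perp H\in C^\alpha$ and one smooth datum with $\limsup_{\kappa\to0}\D_\kappa(\tin,1)>0$.

We determine exactly how regular such a field can be. At that regularity we treat all data and all small diffusivities. A \emph{modulus} is a continuous, concave, non-decreasing function $\omega\not\equiv0$ on $[0,\infty)$ with $\omega(0)=0$. We write $u\in C^\omega$ if $|u(x)-u(x')|\le C\omega(|x-x'|)$. The relevant condition is
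\begin{equation}\label{MOD}\tag{MOD}
\int_0^1\frac{dr}{\sqrt{r\,\omega(r)}}<\infty .
\end{equation}

\begin{theorem}\label{thm:main}
Let $\omega$ be a modulus.
\begin{enumerate}
\item If \eqref{MOD} fails, then $\lim_{\kappa\to0}\D_\kappa(\tin,T)=0$ for every autonomous divergence-free $u\in C^\omega(\T^2;\R^2)$, every $\tin\in L^2$ and every $T>0$.
\item If \eqref{MOD} holds, there is an autonomous divergence-free $u\in C^\omega(\T^2;\R^2)$ such that, for every non-constant $\tin\in L^2$,
\[
\liminf_{\kappa\to0}\D_\kappa(\tin,1)>0\qquad\text{and}\qquad \lim_{t\to\infty}\,\sup_{\kappa>0}\Big\|\theta_\kappa(t)-\int_{\T^2}\tin\Big\|_{L^2}=0 .
\]
\item If \eqref{MOD} holds, there is also $H\in C^1(\T^2)$ such that $u=\nabla^\perp H\in C^\omega$ has the following property. Let $\I\subset L^2$ consist of the steady states which are functions of $H$ on each of the strips $\{0<x_2<\frac12\}$ and $\{\frac12<x_2<1\}$, and let $\Pi$ be the orthogonal projection onto $\I$. Then, for every $\tin\in L^2\setminus\I$,
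\[
\liminf_{\kappa\to0}\D_\kappa(\tin,1)>0\qquad\text{and}\qquad \lim_{t\to\infty}\,\limsup_{\kappa\to0}\|\theta_\kappa(t)-\Pi\tin\|_{L^2}=0 .
\]
For $\tin\in\I$ one has $\lim_{\kappa\to0}\D_\kappa(\tin,T)=0$ for all $T$.
\end{enumerate}
\end{theorem}

\begin{remark}[The threshold is not Osgood's]
For time-dependent fields, Liss, Luan and Tan \cite{LLT} proved that anomalous dissipation is possible in $L^\infty_tC^\omega_x$ exactly when $\int_0^1dr/\omega(r)<\infty$. If $\omega(r)=r|\log r|^p$ near $0$, their condition reads $p>1$, whereas \eqref{MOD} reads $p>2$. Any $p>2$ gives fields lying in all the spaces $C^\alpha$, $\alpha<1$, at once. By Section~\ref{sec:absence}, \eqref{MOD} is also the exact condition for the existence of an autonomous divergence-free $C^\omega$ field whose transport equation has non-unique bounded solutions.
\end{remark}

\begin{remark}[The exceptional data]
It is observed in \cite[Remark 1.2]{JS} that a periodic stream function never dissipates anomalously, and it is asked there whether one field can dissipate every datum that is not a steady state. Part (iii) answers this affirmatively. The field in (ii) escapes the obstruction because its mean is not zero, so that it has no periodic stream function.
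\end{remark}

\begin{remark}[No uniformity in the datum]
The time-dependent field of Hess-Childs and Rowan \cite{HCR} dissipates all the variance of every datum in finite time. No bounded autonomous field $u\ne0$ on $\T^2$ dissipates even a fixed fraction of the variance of every datum by a fixed time. Indeed, write $u=\nabla^\perp\tilde H$, where $\tilde H=\ell\cdot x+H$ and $H$ is periodic. Choose $N_j\to\infty$ and $k_j\in\Z^2$ with $N_j\ell-2\pi k_j\to0$, and set $f_j=\cos(2\pi k_j\cdot x+N_jH)$. Then $u\cdot\nabla f_j\to0$ uniformly, so $\limsup_{\kappa\to0}\D_\kappa(f_j,T)\to0$ by \eqref{eq:slow} below. On the other hand, $\tilde H$ has an absolutely continuous distribution on $\{u\neq0\}$. By the Riemann--Lebesgue lemma the variance of $f_j$ stays bounded below.
\end{remark}

The Obukhov--Corrsin--Yaglom theory predicts that a $C^\alpha$ field can dissipate a scalar which remains bounded in $C^\beta$, provided $\alpha+2\beta<1$. Colombo, Crippa and Sorella \cite{CCS} realised this whole range with time-dependent fields and bounds in $L^2_tC^\beta_x$. The same problem for two-dimensional autonomous fields is left open in \cite[Section 1]{JS}. It has a negative answer for all exponents.

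\begin{theorem}\label{thm:yaglom}
Let $u\in L^\infty(\T^2;\R^2)$ be autonomous and divergence-free, let $\tin\in L^\infty$ and let $\kappa_q\to0$. If $\{\theta_{\kappa_q}\}_q$ is bounded in $L^1((0,T);C^\beta(\T^2))$ for some $\beta>0$, then $\D_{\kappa_q}(\tin,T)\to0$.
\end{theorem}

We now describe the closest earlier work and what we take from it.

\emph{Time-dependent fields.} The first deterministic example is due to Drivas, Elgindi, Iyer and Jeong \cite{DEIJ}. Fields that dissipate all sufficiently regular data were built by Armstrong and Vicol \cite{AV} through homogenization (see also \cite{BSW}) and by Elgindi and Liss \cite{EL} through alternating shears. These constructions, like those of \cite{CCS,HCR,LLT}, use time dependence in an essential way.

\emph{The weak Sard property.} Alberti, Bianchini and Crippa \cite{ABC14} characterised uniqueness for planar autonomous transport by a weak Sard property of the stream function. They showed in \cite{ABC13} that it can fail in H\"older classes. Uniqueness excludes anomalous dissipation \cite{DEIJ,Row}. Bagnara, Boutros, De Lellis and Mayboroda \cite{BBDM} used this for random fields and conjectured that failure of the property implies anomalous dissipation, which Pappalettera \cite{Pap} disproved. Our proof of (i) follows the known route through uniqueness. The new ingredient is the sharp Sard-type result in Proposition~\ref{prop:sard}.

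\emph{Dissipation on a fat Cantor set.} From \cite{JS}, itself inspired by \cite{ABC13}, we take the idea of leading the streamlines through nested, alternately rotated rectangles into a stagnant set of positive area. Our stream function is a variant of Whitney's example \cite{Whi}, modelled on Peano's curve \cite{Pea}. The proof in \cite{JS} follows stochastic trajectories through super-exponentially separated scales, for one sequence of diffusivities. We use geometric scales, and we replace the study of trajectories by two test function arguments that work for every small diffusivity. Our method is qualitative: it gives no rates, and it does not show that $\theta_\kappa$ converges as $\kappa\to0$.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} collects known facts, and Section~\ref{sec:absence} proves Theorem~\ref{thm:main}(i). Section~\ref{sec:ideas} explains the strategy for (ii) and (iii). The parameters are fixed in Section~\ref{sec:param} and the fields are built in Section~\ref{sec:constr}. Section~\ref{sec:rigid} describes the solutions that do not dissipate. Theorem~\ref{thm:main} is completed in Section~\ref{sec:proof}, and Theorem~\ref{thm:yaglom} is proved in Section~\ref{sec:yaglom}.

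\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Notation}
We set $\nabla^\perp=(-\partial_2,\partial_1)$. The Lebesgue measure of a set $E$ is $|E|$. The norm and scalar product of $L^2(\T^2)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. Constants implicit in $\lesssim$ and $\approx$ are absolute unless stated otherwise, and those in $\lesssim_\omega$ may depend on $\omega$. For a modulus, $r/\omega(r)$ is non-decreasing. In particular $r\lesssim_\omega\omega(r)$ on $[0,1]$.

\subsection{Preliminaries}
For bounded divergence-free $u$, \eqref{ADE} has a unique solution $\theta_\kappa(t)=P^\kappa_t\tin$ in $C_tL^2_x\cap L^2_{t,\mathrm{loc}}H^1_x$, and \eqref{E} holds. The semigroup $P_t^\kappa$ is contractive on $L^2$ and on $L^\infty$, and its adjoint is the semigroup of $-u$. The map $\D_\kappa(\cdot,T)^{1/2}$ is a seminorm bounded by $\|\cdot\|$. For Lipschitz $\varphi$ and $s<t$, the equation and \eqref{E} give
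\begin{equation}\label{eq:equi}
|\langle\theta_\kappa(t)-\theta_\kappa(s),\varphi\rangle|\le\|\tin\|\big((t-s)\|u\cdot\nabla\varphi\|+\sqrt{\kappa(t-s)}\,\|\nabla\varphi\|\big).
\end{equation}
Thus bounded families of solutions with $\kappa\le1$ are precompact in $C([0,T];L^2_{\rm weak})$. Taking $\tin=\varphi$, we also get
\begin{equation}\label{eq:slow}
\D_\kappa(\varphi,T)+\|P_T^\kappa\varphi-\varphi\|^2=2\langle\varphi-P^\kappa_T\varphi,\varphi\rangle\le2\|\varphi\|\big(T\|u\cdot\nabla\varphi\|+\sqrt{\kappa T}\,\|\nabla\varphi\|\big).
\end{equation}

We use two results of Alberti, Bianchini and Crippa.

\begin{theorem}\label{thm:ABC}
Let $H:\R^2\to\R$ be Lipschitz with compact support.
\begin{enumerate}
\item \cite[Theorem 4.7]{ABC14} Suppose that $H_\#(\one_{\{\nabla H=0\}}\Leb^2)$ is singular with respect to $\Leb^1$. Then every bounded weak solution of $\partial_t\theta+\diver(\theta\nabla^\perp H)=0$ with zero initial datum vanishes.
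\item \cite{ABC13}, \cite[Section 2]{ABC14} For a.e.\ $h$ the set $\{H=h\}$ has finite length. Its connected components that are not points are countably many and cover it up to an $\Haus^1$-null set. Each of them is a simple closed curve with a Lipschitz parametrisation whose velocity is $\nabla^\perp H/|\nabla H|$ a.e.
\end{enumerate}
\end{theorem}

The hypothesis in (i) is a stronger form of the weak Sard property of \cite{ABC14}.

\section{A criterion for the absence of anomalous dissipation}\label{sec:absence}

\begin{proposition}\label{prop:sard}
Suppose that \eqref{MOD} fails, and let $H\in C^1_c(\R^2)$ with $\nabla H\in C^\omega$. Then $H_\#(\one_{\{\nabla H=0\}}\Leb^2)$ is singular with respect to $\Leb^1$.
\end{proposition}

\begin{proof}
Replacing $\omega$ by $C(\omega(r)+r)$, we may assume that $\omega$ is strictly increasing and that $|\nabla H(z)-\nabla H(z')|\le\omega(|z-z'|)$. Suppose the conclusion is false. Then there are $M>0$ and a bounded Borel set $A\subset\{\nabla H=0\}$ with $|A|>0$ and
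\[
|A\cap H^{-1}(E)|\le M|E|\qquad\text{for all Borel sets }E\subset\R .
\]
Put $\eta=1/(64M)$. Call a segment of length $r$ \emph{good} if it meets $A$ and the oscillation of $H$ on it is at least $\eta r^2$.

\textbf{Step 1: there are many good segments.} By the density theorem, for all small $r$ at least $|A|/(2r^2)$ squares of the grid of mesh $r$ are filled by $A$ in proportion at least $3/4$. Pick independent uniform points $z=(x,y)$ and $z'=(x',y')$ in such a square. With probability at least $\frac9{16}-4M\eta=\frac12$, both lie in $A$ and $|H(z)-H(z')|\ge2\eta r^2$. In that case, comparing with $H(x',y)$, either the horizontal section of the square through $z$ or the vertical one through $z'$ is good. So in one of the two directions at least a quarter of the sections are good.

\textbf{Step 2: the contribution of a good segment.} Given a small $t>0$, define $r$ by $\eta r^2=t\,\omega^{-1}(t)$. We claim that on a good segment
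\[
\int|\nabla H|\one_{\{|\nabla H|\le2t\}}\,d\Haus^1\ge\eta r^2 .
\]
This is clear if $|\nabla H|\le 2t$ on the whole segment. Otherwise, since $\nabla H$ vanishes somewhere on it, there is a subsegment on which $|\nabla H|$ passes from $t$ to $2t$ while staying between these values. Its length is at least $\omega^{-1}(t)$, and the claim follows.

\textbf{Step 3: summation over scales.} Let $N$ be a bounded neighbourhood of $\overline A$. By the first two steps there are $c,t_0>0$ such that
\[
\int_N|\nabla H|\one_{\{|\nabla H|\le2t\}}\ge\frac{|A|}{2r^2}\cdot\frac r4\cdot\eta r^2=c\sqrt{t\,\omega^{-1}(t)}\qquad\text{for }0<t\le t_0 .
\]
Integrating against $t^{-2}dt$ and using Fubini's theorem on both sides gives
\[
2|N|\ge c\int_0^{t_0}t^{-3/2}\sqrt{\omega^{-1}(t)}\,dt=c\int_0^{\omega^{-1}(t_0)}\big(\omega(s)^{-1/2}-t_0^{-1/2}\big)\frac{ds}{\sqrt s}.
\]
The last integral is infinite because \eqref{MOD} fails. This is a contradiction.
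\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
We first show that a bounded solution $\theta$ of $\partial_t\theta+u\cdot\nabla\theta=0$ on $(0,T)\times\T^2$ with zero datum vanishes. Lift $u$ and $\theta$ to $\R^2$, and let $\chi\in C_c^\infty$ equal $1$ on the ball $B_R$. Cutting off a stream function gives $H\in C_c^1$ with $\nabla H\in C^\omega$ and $\nabla^\perp H=u$ near the support of $\chi$. Then $\chi\theta$ solves the transport equation of $\nabla^\perp H$ with zero datum and source $\theta u\cdot\nabla\chi$. By Proposition~\ref{prop:sard} and Theorem~\ref{thm:ABC}(i), it is the only bounded solution. It is therefore the weak$*$ limit of the solutions with the same source and mollified velocity. These vanish on $B_{R-1-T\|u\|_{L^\infty}}$ by the method of characteristics. Since $R$ is arbitrary, $\theta=0$. The same holds for $-u$.

We conclude by time reversal, as in \cite{DEIJ,Row}. By density we may take $\tin\in L^\infty$. Then $\theta_\kappa$ converges in $C([0,T];L^2_{\rm weak})$ to the unique bounded solution $\theta$ of the transport equation, so
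\[
\|\theta(T)\|\le\liminf_{\kappa\to0}\|\theta_\kappa(T)\|\le\|\tin\| .
\]
The same inequality for the field $-u$ and the solution $\theta(T-\cdot)$ gives $\|\tin\|\le\|\theta(T)\|$. Now \eqref{E} yields the claim.
\end{proof}

\section{Main ideas and overview of the proof}\label{sec:ideas}

This section is informal. We start from a uniform flow across a rectangle. We split the rectangle into three columns separated by thin gaps, and redirect the flow so that each column is crossed uniformly by one third of the streamlines. Iterating gives a Cantor set $S$ on which the velocity vanishes. Almost every streamline through the rectangle meets $S$ at exactly one point.

A cell of size $r$ carries a flux $r^2$. If its gaps have width $\gamma r$, the velocity in them is $r/\gamma$ and its gradient is $\gamma^{-2}$. The field is thus in $C^\omega$ if $\gamma^{-2}\lesssim\omega(r)/r$, while $|S|>0$ if the numbers $\gamma$ are summable over geometric scales. These two requirements are compatible exactly under \eqref{MOD}.

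Now suppose that a family of solutions does not dissipate, and consider the cells of size $r\approx\sqrt\kappa$. The stream function oscillates by only $O(\kappa)$ on each of them. We draw two conclusions.
\begin{itemize}
\item Testing the equation with one bump in each cell shows that the scalar does not change in time on $S$.
\item A Peano-type polygon through these cells separates the fluid approaching $S$ from the fluid leaving it. Testing with the smoothed indicator of one side shows that the value carried by a streamline equals the value at the point where it meets $S$.
\end{itemize}
Hence the limiting scalar is stationary and constant along whole streamlines. To finish, we insert the construction into a background flow so that almost every trajectory meets a copy of $S$ in bounded time.

\section{Choice of the parameters}\label{sec:param}

Until the end of Section~\ref{sec:proof} we assume \eqref{MOD}. For $n\ge0$ set
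\begin{equation}\label{eq:param}
r_n=3^{-n/2},\qquad \gamma_n=c_\omega\Big(\sqrt{\frac{r_n}{\omega(r_n)}}+\frac1{(n+1)^2}\Big).
\end{equation}
The sequence $\gamma_n$ is non-increasing. It is summable, because $\sqrt{r_n/\omega(r_n)}\lesssim\int_{r_n}^{r_{n-1}}(r\omega(r))^{-1/2}dr$ for $n\geq1$. We choose $c_\omega>0$ so that
\begin{equation}\label{eq:small}
\sum_{n\ge0}\gamma_n\le\gamma_*\le\frac1{10},
\end{equation}
where $\gamma_*$ is an absolute constant determined in the proof of Lemma~\ref{lem:curve}.

\section{Construction of the velocity field}\label{sec:constr}

\subsection{The building block}
Let $G(x,y)=3x+y$ and $Q=[-1,1]^2$, so that $G(Q)=[-4,4]$. Given $\gamma\in(0,\frac1{10}]$, put $s=1-\gamma$, $\mu=\gamma/100$ and
\[
Q^+=\{|x|\le1+4\mu,\ |y|\le1+6\mu\},\qquad Q^{++}=\{|x|\le1+5\mu,\ |y|\le1+9\mu\}.
\]
Define three affine maps by
\[
A_{\pm1}(x,y)=\Big(\frac{y\pm2}3,\,x\Big),\qquad A_0(x,y)=s\Big(\frac y3,\,-x\Big).
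\]
The sets $A_{-1}(Q)$ and $A_1(Q)$ are the left and right thirds of $Q$, and $A_0(Q)$ is the middle third shrunk by the factor $s$. Moreover
\begin{equation}\label{eq:children}
\begin{aligned}
A_{-1}(Q^{++})&=[-1-3\mu,-\tfrac13+3\mu]\times[-1-5\mu,1+5\mu]=-A_1(Q^{++}),\\
A_0(Q^{++})&\subset\{|x|\le\tfrac13-4\mu,\ |y|\le s(1+5\mu)\}.
\end{aligned}
\end{equation}
These three sets are disjoint and lie in the interior of $Q^+$.

\begin{lemma}\label{lem:block}
There is $W=W_\gamma\in C^\infty(\R^2)$ with the following properties.
\begin{enumerate}
\item $W=G$ outside $Q^+$, and $W\circ A_i=(8i+G)/3$ on $Q^{++}$ for $i=-1,0,1$.
\item $\partial_xW\ge1$, and $|\nabla^l(W-G)|\lesssim\gamma^{-l}$ for $l=0,1,2$.
\item There is a union $F$ of four straight strips of width $\mu$ such that $|\nabla W|\lesssim1+\gamma^{-1}d\,\one_F$, where $d$ is the distance to $\{\pm(1,1)\}$. On $Q$ the same bound holds with $d$ the distance to $\{\pm(-\frac13,1)\}$.
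\item The trajectory $\{W=h\}$ of $\nabla^\perp W$ spends in $Q^{++}\setminus\bigcup_iA_i(Q)$ a time
\[
\lesssim\gamma\log\Big(2+\frac1{\gamma+\dist(h,\{\pm4/3\})}\Big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a smooth $\eta$ with $\eta=0$ on $(-\infty,0]$, $\eta=1$ on $[1,\infty)$ and $\eta'>0$ on $(0,1)$. Set
\begin{gather*}
\eta_1(x)=\eta\Big(\frac{x+1+4\mu}\mu\Big),\qquad\eta_2(x)=\eta\Big(\frac{x+\frac13-3\mu}\mu\Big),\qquad\zeta(y)=1-\eta\Big(\frac{|y|-1-5\mu}\mu\Big),\\
k(y)=\Big(1+\frac1s\Big)\int_0^y\zeta(t/s)\,dt,\qquad D(x,y)=2-k(y)+\frac{\gamma x}s .
\end{gather*}
For $x\le0$ define
\begin{equation}\label{eq:W}
W(x,y)=G(x,y)+\zeta(y)\big[-2(1+x)\eta_1(x)+D(x,y)\eta_2(x)\big].
\end{equation}
Near $x=0$ the bracket equals $(\gamma/s-2)x-k(y)$, which is odd in $(x,y)$. So $W$ extends smoothly to $\R^2$ by $W(-z)=-W(z)$, and it suffices to check the properties for $x\le0$.

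By \eqref{eq:children}, $W=x+y-2$ on $A_{-1}(Q^{++})$ and $W=(x-y)/s$ on $A_0(Q^{++})$. This gives (i).

We have $2-k(y)=\gamma+(1+1/s)(s-y)$ for $|y|\le s$. Also $k$ is non-decreasing and $|k|\le(1+s)(1+6\mu)\le2-0.88\gamma$. Since $\gamma/(3s)\le0.38\gamma$, it follows that
\begin{equation}\label{eq:D}
D\approx\gamma+|1-y|\qquad\text{for }-\tfrac13\le x\le0,\quad |y|\le1+6\mu .
\end{equation}
On the support of $\eta_1'$ we have $-4\mu\le1+x<0$. Therefore
\begin{equation}\label{eq:Wx}
\partial_xW\ge1+\zeta D\eta_2'\ge1 .
\end{equation}
The other bounds in (ii) are immediate from \eqref{eq:W}.

Only two terms of $\nabla W$ are not $O(1)$. One is $\zeta D\eta_2'$, which is supported in a vertical strip and is controlled by \eqref{eq:D}. The other is $\zeta'$ times the bracket. It is supported in two horizontal strips disjoint from $Q$ and is $O(|1+x|/\gamma)$. This proves (iii).

For (iv), note that $\dot y=\partial_xW\ge1$, so the time spent in $\{s\le|y|\le1+9\mu\}$ is $O(\gamma)$. It remains to consider $|y|\le s$ and $x\in[-1-5\mu,-1]\cup[-\frac13,-\frac s3]$. There
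\[
-\dot x=\partial_yW=1-(1+1/s)\eta_2(x).
\]
Where $\eta_2\notin[\frac14,\frac34]$ we have $|\partial_yW|\ge\frac14$. Each such value of $x$ is then visited at most once, and the time spent is $O(\gamma)$. Where $\eta_2\in[\frac14,\frac34]$ we have $\eta_2'\gtrsim1/\gamma$, and on the trajectory
\[
|h+\tfrac43|=|(x+\tfrac13)+(y-1)+D\eta_2|\lesssim\gamma+|1-y| .
\]
By \eqref{eq:D} and \eqref{eq:Wx}, $\dot y\gtrsim\gamma^{-1}(\gamma+|h+\frac43|+|1-y|)$ there. Integrating $dy/\dot y$ gives (iv).
\end{proof}

\subsection{The model field in the plane}
To a word $(i_0,\dots,i_{n-1})\in\{-1,0,1\}^n$ we associate the map $A_K=A_{i_0}\circ\dots\circ A_{i_{n-1}}$, where $A_{i_j}$ is taken with parameter $\gamma_j$, and the \emph{cell} $K=A_K(Q)$. Let $\K_n$ be the family of these $3^n$ cells, with $\K_0=\{Q\}$. Appending a letter $i$ gives the \emph{child} $K_i\subset K$. For $K\in\K_n$ we set $K^+=A_K(Q^+)$ and $K^{++}=A_K(Q^{++})$, with parameter $\gamma_n$, and
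\[
a_K=A_K(-1,-1),\qquad b_K=A_K(1,1),\qquad c_K=8\sum_{j<n}i_j3^{-j-1},\qquad I_K=c_K+3^{-n}[-4,4].
\]
Note that $a_{K_{-1}}=a_K$ and $b_{K_1}=b_K$. The $I_K$, $K\in\K_n$, are the triadic subintervals of $[-4,4]$ of length $8\cdot3^{-n}$. Since $\gamma_{n+1}\le\gamma_n$, the sets $K_i^{++}$ are disjoint and lie in the interior of $K^+$.

For the norm $(3x^2+y^2)^{1/2}$, the maps $A_i$ are similarities of ratio $3^{-1/2}$ or $3^{-1/2}s$. By \eqref{eq:small}, $A_K$ therefore multiplies all distances by a factor $\approx r_n$. In particular $K$ is a rectangle with sides $\approx r_n$, parallel to the axes. Let
\[
S=\bigcap_n\bigcup_{K\in\K_n}K=\bigcap_n\bigcup_{K\in\K_n}K^{++}.
\]
Passing from a cell of $\K_j$ to its children removes a fraction $O(\gamma_j)$ of its area. Hence
\begin{equation}\label{eq:area}
|K^{++}\setminus S|\lesssim3^{-n}\sum_{j\ge n}\gamma_j\qquad\text{for }K\in\K_n .
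\end{equation}

Define $\Psi_0=G$ and
\[
\Psi_{n+1}=\Psi_n+3^{-n}\sum_{K\in\K_n}(W_{\gamma_n}-G)\circ A_K^{-1},\qquad v_n=\nabla^\perp\Psi_n .
\]
The term indexed by $K$ is supported in $K^+$. By Lemma~\ref{lem:block}(i) and induction,
\begin{equation}\label{eq:affine}
\Psi_n=c_K+3^{-n}G\circ A_K^{-1},\qquad\Psi_{n+1}=c_K+3^{-n}W_{\gamma_n}\circ A_K^{-1}\qquad\text{on }K^{++},\ K\in\K_n .
\end{equation}
Thus $|v_n|\lesssim r_n$ on $K^{++}$, and no $\Psi_n$ has a critical point.

\begin{lemma}\label{lem:reg}
The functions $\Psi_n$ converge in $C^1$ to a function $\Psi$ with $\|\Psi-\Psi_n\|_{L^\infty}\lesssim r_n^2$. The field $v=\nabla^\perp\Psi$ belongs to $C^\omega$. It vanishes on $S$, and it is smooth and non-zero outside $S$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:block}(ii) gives $|\nabla^l(\Psi_{n+1}-\Psi_n)|\lesssim r_n^2(\gamma_nr_n)^{-l}$ for $l\le2$. The case $l=0$ is the first bound. By \eqref{eq:param},
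\[
\|v-v_n\|_{L^\infty}\lesssim\sum_{j\ge n}\frac{r_j}{\gamma_j}\lesssim_\omega\sum_{j\ge n}\sqrt{r_j\omega(r_j)}\lesssim\sqrt{r_n\omega(r_n)}\lesssim_\omega\omega(r_n).
\]
Each modification takes place where the previous function is affine, so the second derivatives do not add up. Hence $\|\nabla v_n\|_{L^\infty}\lesssim\gamma_n^{-2}\lesssim_\omega\omega(r_n)/r_n$. For $r_{n+1}<|z-z'|\le r_n$ these two bounds give $|v(z)-v(z')|\lesssim_\omega\omega(|z-z'|)$. Finally, $|v_n|\lesssim r_n$ on $S$, and near any point outside $S$ we have $\Psi=\Psi_n$ for large $n$.
\end{proof}

The function $\Psi$ maps $S\cap K$ onto $I_K$. If $h\in(-4,4)$ is not an endpoint of any $I_K$, there is a unique $p(h)\in S$ with $\Psi(p(h))=h$. Put
\[
\rho_n=\sum_{K\in\K_n}\frac{|I_K|}{|K|}\one_K .
\]
On the cells of $\K_{n+1}$ we have $\rho_{n+1}/\rho_n=1+O(\gamma_n)$. So $\rho_n$ converges in $L^1$ to a function $\rho\approx\one_S$ with $\int_K\rho=|I_K|$ for every cell. It follows that $\Psi_\#(\rho\Leb^2)$ is the Lebesgue measure on $[-4,4]$, and that
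\begin{equation}\label{eq:rho}
\int_Kf\rho=\int_{I_K}f(p(h))\,dh\qquad\text{for every cell $K$ and every }f\in L^\infty .
\end{equation}

\begin{lemma}\label{lem:levels}
The trajectories of $v$ in $\R^2\setminus S$ have the following properties.
\begin{enumerate}
\item For $|h|>4$, the set $\{\Psi=h\}$ is a single trajectory. For a.e.\ $h\in(-4,4)$ it consists of $p(h)$, an \emph{incoming} trajectory from infinity to $p(h)$, and an \emph{outgoing} trajectory from $p(h)$ to infinity. If $h\in I_K$, each of the two crosses $\partial K^{++}$ exactly once.
\item There are finite numbers $t_m\to0$ such that, for every $h$, the trajectories in $\{\Psi=h\}$ spend a total time at most $t_m$ in $\bigcup_{K\in\K_m}K^{++}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The function $\Psi_n$ has no critical points, so its level sets contain no closed curves. It equals $G$ outside $Q^+$. Hence each level set is a single curve going to infinity at both ends.

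For $K\in\K_n$ and $N\ge n$, the function $\Psi_N$ attains its extrema over $K^{++}$ on the boundary, where it equals $\Psi_n$. So $\Psi(K^{++})=\Psi_n(K^{++})$, and this interval lies in the $\gamma_n3^{-n}$-neighbourhood of $I_K$. In particular a level set of $\Psi$ meets at most two of the sets $K^{++}$, $K\in\K_n$. If $|h|>4$, it meets none for large $n$.

By the Borel--Cantelli lemma, for a.e.\ $h\in(-4,4)$ and all large $n$ the level set meets exactly one of them, the one containing $p(h)$. The curve $\{\Psi_n=h\}$ crosses that rectangle along one segment, and agrees with $\{\Psi=h\}$ outside it. Letting $n\to\infty$ gives the two trajectories. If $h\in I_K$, the level set meets $\partial K^{++}$ in just two points, because $\Psi$ coincides there with an affine function.

(ii) Let $E_n=\{c_K\pm\frac43 3^{-n}:K\in\K_n\}$, and put
\[
d_n=3^n\dist(h,E_n),\qquad L_n=\log\Big(2+\frac1{\gamma_n+d_n}\Big).
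\]
On $K^{++}\setminus\bigcup_iK_i^{++}$, $K\in\K_n$, we have $\Psi=\Psi_{n+1}$. Since $|\det\nabla A_K|\approx3^{-n}$, the rescaling in \eqref{eq:affine} changes travel times by a bounded factor. By Lemma~\ref{lem:block}(iv), the time to be estimated is $\lesssim\sum_{n\ge m}\gamma_nL_n$.

We have $L_n\lesssim_\omega n+1$ by \eqref{eq:param}, and $L_n\lesssim1$ if $d_n>1$. For $n<n'$, the sets $E_n$ and $E_{n'}$ are disjoint subsets of $-4+8\cdot3^{-n'-1}\Z$. So $d_{n'}\le1$ implies $d_n\ge3^{n-n'}$, and then $L_n\lesssim n'-n$. Apply this to consecutive indices with $d_n\le1$ in the range $N\le n+1<2N$, and use the first bound for the last such index. We obtain $\sum_{N\le n+1<2N}L_n\lesssim_\omega N$, and therefore
\[
\sum_{n\ge m}\gamma_nL_n\lesssim_\omega\sum_{l:\,2^{l+1}>m+1}2^l\gamma_{2^l-1}.
\]
By Cauchy's condensation test, this is the tail of a convergent series.
\end{proof}

\subsection{The velocity fields on the torus}\label{sec:torus}
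Let $U=\{|G|<5,\ |y|<2\}$, which contains $Q^{++}$. We use a smooth background field $\bar u=\nabla^\perp\bar H$ on $\T^2$, where $\bar H$ may be only locally defined. We also use a countable family of disjoint open \emph{boxes} $V$, each with a diffeomorphism $\Phi:V\to U$. We require the following, with constants that may depend on the background but not on the box.
\begin{itemize}
\item[(B1)] On $V$ we have $\bar H=c_V+a_V\,G\circ\Phi$ for constants $c_V,a_V$. Moreover $\Phi$ maps $\bar u$ to $\lambda\nabla^\perp G$, where $\lambda>0$ does not depend on $V$.
\item[(B2)] For some $\ell\in(0,1]$ depending on $V$, we have $|a_V|\lesssim\ell^2$, $\Lip\Phi\lesssim\ell^{-1}$ and $\Lip\nabla\Phi\lesssim\ell^{-2}$.
\item[(B3)] There is $T_0$ such that, in every time interval of length $T_0$, almost every trajectory of $\bar u$ crosses some box completely at a level $|G\circ\Phi|<4$.
\end{itemize}

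\emph{Background for Theorem~\ref{thm:main}(ii).} Let $\bar u$ be a constant vector with irrational slope. Take one small parallelogram $V$ with two sides parallel to $\bar u$, and an affine $\Phi$. Property (B3) follows from the minimality of the flow and compactness. In this case $\I$ denotes the space of constants.

\emph{Background for Theorem~\ref{thm:main}(iii).} Let $\bar H=\sin^2(\pi x_2)$, so that $\bar u=(\bar u_1(x_2),0)$. For $j\in\Z$ put $h_j=4^j/(1+4^j)$ and $J_j=[h_j,h_{j+1}]$. Let $J_j'$ be the open interval with the same centre $e_j$ and length $\frac54|J_j|$. Since $|J_{j+1}|/|J_j|\in(\frac14,4)$, the interval $J_j'$ meets only $J'_{j\pm1}$. Put $\ell=2^{-|j|}$. Then $|J_j|\approx\ell^2$, and $|\bar u_1|\approx\ell$ where $\bar H\in J_j'$. In each of the two strips, for each $j$ and each odd multiple $c\in\R/\Z$ of $\ell/2$, let
\[
V=\{\bar H\in J_j',\ |x_1-c|<\tau|\bar u_1(x_2)|\},\qquad G\circ\Phi=\frac{8(\bar H-e_j)}{|J_j|},\qquad y\circ\Phi=\frac{2(x_1-c)}{\tau\bar u_1(x_2)} .
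\]
The centres $c$ for $j$ and $j\pm1$ are at least $\ell/4$ apart, so the boxes are disjoint for a small absolute $\tau>0$. Properties (B1) and (B2) follow by differentiation, with $\lambda=2/(3\tau)$. Property (B3) holds because both the speed and the spacing of the boxes are $\approx\ell$. In this case $\I$ is the space in Theorem~\ref{thm:main}(iii).

In both cases we define
\[
H=c_V+a_V\,\Psi\circ\Phi\ \text{ on each box }V,\qquad H=\bar H\ \text{ elsewhere},\qquad u=\nabla^\perp H .
\]
By (B1), $a_V\det\nabla\Phi=\lambda$. So $\Phi$ has constant Jacobian and maps $u$ to $\lambda v$. On each box $u-\bar u$ has compact support. By (B2) and concavity, its modulus of continuity is $\lesssim_\omega\ell\,\omega(r/\ell)+r\lesssim_\omega\omega(r)$. The boxes are disjoint, so $u\in C^\omega$.

Let $\Sigma$ be the union of the sets $\Phi^{-1}(S)$, and let $O=\{u\ne0\}$. These two sets partition $\T^2$ up to a null set, and $u$ is smooth on $O$. By Lemma~\ref{lem:levels}, almost every trajectory entering a box at a level in $(-4,4)$ ends on $\Sigma$ within a bounded time. At levels outside $[-4,4]$, it leaves the box within a bounded time, at the same point as the trajectory of $\bar u$. All crossings of boxes by $\bar u$ take the same time. So (B3) implies that almost every maximal trajectory in $O$ starts at a point $p^-\in\Sigma$ and ends at a point $p^+\in\Sigma$ after a bounded time. Multiplying $\bar H$ and $H$ by a large constant, we arrange that
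\begin{equation}\label{eq:short}
\text{almost every maximal trajectory in $O$ has duration less than }1 .
\end{equation}
Here a null set of levels in a box corresponds to a null subset of $O$, by the coarea formula and the smoothness of the flow in $O$.

\begin{lemma}\label{lem:I}
\begin{enumerate}
\item Let $f\in L^\infty(\T^2)$. Suppose that, on almost every maximal trajectory in $O$, $f=f(p^-)=f(p^+)$ a.e. Then $f\in\I$.
\item If $f\in\I$ and $T>0$, then $P_T^\kappa f\to f$ in $L^2$ as $\kappa\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:levels}(i) and \eqref{eq:rho}, in each box $f=\psi_V(H)$ a.e.\ for some function $\psi_V$. Define $\bar f=\psi_V(\bar H)$ in each box and $\bar f=f$ elsewhere. Then $\bar f=f$ near the boundary of each box, so $\bar f$ is invariant under the flow of $\bar u$. In the first case $\bar f$ is constant by ergodicity, and then so is $f$. In the second case $\bar f$ is a function of $\bar H$ on each strip, and $f$ is the same function of $H$.

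(ii) Lipschitz functions $\varphi\in\I$ with $u\cdot\nabla\varphi=0$ are dense in $\I$. In the second case, take $\psi(H)$ on each strip with $\psi\in C_c^1((0,1))$. Now apply \eqref{eq:slow}.
\end{proof}

\section{Rigidity results}\label{sec:rigid}

\subsection{Statements and proof of Proposition~\ref{prop:rigid}}
Let $u$ be either of the fields of Section~\ref{sec:torus}.

\begin{proposition}\label{prop:rigid}
Let $J$ be a bounded open interval with $|J|\ge1$, let $\kappa_q\to0$, and fix a sign. Let $\theta_q$ solve $\partial_t\theta_q\pm u\cdot\nabla\theta_q=\kappa_q\Delta\theta_q$ on $J\times\T^2$, with
\[
\kappa_q\int_J\|\nabla\theta_q\|^2\,dt\to0 .
\]
Let $w_q=\beta(\theta_q)$, where $\beta\in C^2(\R)$ and $\beta,\beta',\beta''$ are bounded. Then:
\begin{enumerate}
\item $w_q-\fint_Jw_q\,dt\to0$ in $L^1(J\times\Sigma)$;
\item every weak$*$ limit point of $w_q$ is independent of time and belongs to $\I$. It vanishes identically if it vanishes on $\Sigma$.
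\end{enumerate}
\end{proposition}

We work in one box at a time, using the following notion.

\begin{definition}\label{def:nd}
A bounded sequence $w_q$ in $L^\infty(J\times U)$, with $w_q\in L^2(J;H^1(U))$, is \emph{non-dissipative} if there are $\kappa_q\to0$ and $\eps_q\to0$ such that $\sqrt{\kappa_q}\,\|\nabla w_q\|_{L^1(J\times U)}\le\eps_q$ and
\begin{equation}\label{eq:nd}
\Big|\iint w_q(\partial_t\varphi+v\cdot\nabla\varphi)\Big|\le\eps_q\big(\|\varphi\|_{L^\infty}+\sqrt{\kappa_q}\,\|\nabla\varphi\|_{L^\infty}\big)
\end{equation}
for all Lipschitz $\varphi$ with compact support in $J\times U$.
\end{definition}

\begin{lemma}\label{lem:freeze}
If $w_q$ is non-dissipative, then $w_q-\fint_Jw_q\,dt\to0$ in $L^1(J\times S)$.
\end{lemma}

\begin{lemma}\label{lem:match}
Let $w_q$ be non-dissipative with weak$*$ limit $w$. Let $\alpha\in C_c^\infty(J)$ and $f=\int_J\alpha w\,dt$. For a.e.\ $h\in(-4,4)$, the function $f$ agrees a.e.\ with a Lipschitz function of time on the incoming and on the outgoing trajectory of level $h$, and both limits at $p(h)$ equal $f(p(h))$.
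\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
We have
\begin{equation}\label{eq:renorm}
\partial_tw_q\pm u\cdot\nabla w_q=\kappa_q\Delta w_q-\kappa_q\beta''(\theta_q)|\nabla\theta_q|^2 .
\end{equation}
Reversing time, we may assume that the sign is $+$. This only changes the sign of the right-hand side, which plays no role below. In the coordinates of any box, and after multiplying time by $\lambda$, \eqref{eq:renorm} shows that $w_q$ is non-dissipative. Lemma~\ref{lem:freeze} and dominated convergence over the boxes give (i).

Let $w$ be a weak$*$ limit point. By (i), $w(t,\cdot)=w_\Sigma$ on $\Sigma$ for a time-independent $w_\Sigma$. In $O$, the function $w$ solves a transport equation with a smooth field. So for almost every maximal trajectory $z:(\sigma^-,\sigma^+)\to O$ there is a bounded $Z$ such that
\[
w(t,z(\sigma))=Z(t-\sigma)\qquad\text{for a.e. }(t,\sigma)\in J\times(\sigma^-,\sigma^+).
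\]
Apply Lemma~\ref{lem:match} to a countable dense family of functions $\alpha$. It gives
\[
\int\alpha(t)Z(t-\sigma^\pm)\,dt=w_\Sigma(p^\pm)\int\alpha ,
\]
so $Z=w_\Sigma(p^\pm)$ a.e.\ on $J-\sigma^\pm$. By \eqref{eq:short} these two intervals overlap, and their union is the domain of $Z$. Thus $w=w_\Sigma(p^-)=w_\Sigma(p^+)$ along the trajectory, at almost all times. Together with Lemma~\ref{lem:I}(i), this proves (ii).
\end{proof}

\subsection{A separating curve}
Fix $R\in\K_m$, an integer $n>m$ and $\delta\in(0,1)$. For $K\in\K_n$, let the \emph{diagonal} $\Delta_K$ be the image under $A_K$ of the oriented segment from $-(1-\delta)(1,1)$ to $(1-\delta)(1,1)$. Put $\epsilon=c_*\delta r_n$, where the absolute constant $c_*>0$ is so small that the $\epsilon$-neighbourhood of $\Delta_K$ lies in $K$.

We define a polygonal path $\Gamma_P$ for each $P\in\K_j$, $j\le n$, by downward recursion. If $j=n$, then $\Gamma_P=\Delta_P$. If $j<n$, then $\Gamma_P$ runs through $\Gamma_{P_{-1}}$, $\Gamma_{P_0}$ and $\Gamma_{P_1}$ in this order, joined by two segments called the \emph{bridges} of $P$. By convexity, the $\epsilon$-neighbourhood of $\Gamma_P$ lies in $P$.

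Finally, prolong the first and last diagonals of $\Gamma_R$ to the corners $a_R$ and $b_R$. From there continue to infinity, outside $R$, along the line through $a_R$ and $b_R$. Call the resulting oriented curve $\Gamma$. Let $\Gamma'$ be its part other than the diagonals, that is, the bridges and the two added \emph{ends}.

\begin{lemma}\label{lem:curve}
If $\delta$ and $\gamma_*$ are below a suitable absolute constant, then $\Gamma$ is simple and
\begin{equation}\label{eq:flux}
\int_{\Gamma'}\Big(\fint_{B_\epsilon(z)}|v_n|\one_{R^{++}}\Big)d\Haus^1(z)\lesssim3^{-m}\Big(\delta+\sum_{j\ge m}\gamma_j\Big).
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1: the bridges.} Let $P\in\K_j$ with $j<n$. The two bridges of $P$ are symmetric about its centre, so we consider the first. In the coordinates given by $A_P$, we have $b_{P_{-1}}=(-\frac13,1)$ and $a_{P_0}=s(-\frac13,1)$, with $s=1-\gamma_j$. Let $\ell_1,\ell_2\approx r_n/r_j$ be the half-sides of the cell of $\K_n$ at the corner $b_{P_{-1}}$. The cell at $a_{P_0}$ has half-sides $s\ell_1,s\ell_2$. So the bridge goes
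\[
\text{from }\ (-\tfrac13-\delta\ell_1,\ 1-\delta\ell_2)\quad\text{ to }\quad s(-\tfrac13+\delta\ell_1,\ 1-\delta\ell_2).
\]
It lies in $\{-\frac23\le x<0\}$ and has slope in $[-3,0]$. Moreover $P_{-1}\subset\{x\le-\frac13\}$ and $P_0\subset\{x\ge-\frac s3\}$. In the original coordinates we draw two conclusions. First, the length of the bridge, and the distance of each of its points from $b_{P_{-1}}$, are $\lesssim\gamma_jr_j+\delta r_n$. Second, each point $z$ of the bridge satisfies
\begin{equation}\label{eq:cone}
|z-e|\lesssim\delta r_n+\dist(z,P')
\end{equation}
for $(P',e)=(P_{-1},b_{P_{-1}})$ and for $(P',e)=(P_0,a_{P_0})$. The same holds trivially for $(P_1,a_{P_1})$, since $\dist(z,P_1)\gtrsim r_j$. The points of the two ends satisfy \eqref{eq:cone} with $(P',e)=(R,a_R)$ and $(R,b_R)$ respectively.

\textbf{Step 2: $\Gamma$ is simple.} There is an absolute $c_1>0$ such that the ball of radius $c_1r_j$ about $a_P$ meets neither the bridges of $P$ nor $P_0\cup P_1$, and symmetrically for $b_P$. By induction, within distance $c_1r_n$ of $a_P$ the path $\Gamma_P$ contains only points of its first diagonal, and within that distance of $b_P$ only points of its last one.

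By \eqref{eq:cone}, for small $\delta$ the first bridge meets $P_{-1}$ and $P_0$ only within distance $c_1r_n$ of $b_{P_{-1}}$ and $a_{P_0}$ respectively. The coordinate $x$ of Step 1 increases strictly along the last diagonal of $P_{-1}$, the bridge, and the first diagonal of $P_0$. Hence the bridge creates no self-intersection. The two bridges lie on opposite sides of $\{x=0\}$. By induction $\Gamma_R$ is simple, and by the first paragraph so is $\Gamma$.

\textbf{Step 3: the velocity near a corner.} A strip of width $b$ occupies a fraction $\lesssim\min(1,b/\epsilon)$ of a ball of radius $\epsilon$. We will use that
\begin{equation}\label{eq:strip}
\frac{\epsilon+b}b\,\min\Big(1,\frac b\epsilon\Big)\le2 .
\end{equation}
Let $P'\in\K_{j'}$ with $j'\le n$, let $e\in\{a_{P'},b_{P'}\}$, and let $z$ satisfy \eqref{eq:cone}. We claim that
\begin{equation}\label{eq:corner}
\fint_{B_\epsilon(z)}|v_n-v_{j'}|\one_{(P')^{++}}\lesssim r_{j'} .
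\end{equation}
Let $j'\le l<n$, and suppose that $B_\epsilon(z)$ meets $K^+$ for some $K\in\K_l$ with $K\subset P'$. Then $\dist(z,P')\le\dist(z,K)\lesssim\epsilon+\gamma_lr_l$, so $|z-e|\lesssim\epsilon+\gamma_lr_l$ by \eqref{eq:cone}. Hence $\dist(e,K)\lesssim(\delta+\gamma_*)r_l$. The cell of $\K_l$ at the corner $e$ contains all points of $P'$ within distance $cr_l$ of $e$, for an absolute $c>0$. So if $\delta$ and $\gamma_*$ are small, $K$ is that cell and $e\in\{a_K,b_K\}$. This fixes $\gamma_*$.

The first bound of Lemma~\ref{lem:block}(iii) and \eqref{eq:strip}, with $b=\gamma_lr_l$, now show that the average of $|v_{l+1}-v_l|\one_{(P')^{++}}$ on $B_\epsilon(z)$ is $\lesssim r_l$. Summing over $l$ gives \eqref{eq:corner}.

\textbf{Step 4: proof of \eqref{eq:flux}.} Let $z$ lie on a bridge of $P\in\K_j$, so that $B_\epsilon(z)\subset P$. By Step 1, the second bound of Lemma~\ref{lem:block}(iii) and \eqref{eq:strip}, the average of $|v_{j+1}|$ on $B_\epsilon(z)$ is $\lesssim r_j$. By \eqref{eq:corner} for the three children of $P$, the same is true of $|v_n|$.

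On the ends, \eqref{eq:corner} with $P'=R$ shows that the integrand in \eqref{eq:flux} is $\lesssim r_m$. It vanishes outside a portion of length $\lesssim\gamma_mr_m+\delta r_n$. Since $R$ contains $3^{j-m}$ cells of $\K_j$, the left-hand side of \eqref{eq:flux} is
\[
\lesssim\sum_{j=m}^{n-1}3^{j-m}r_j(\gamma_jr_j+\delta r_n)=3^{-m}\sum_{j=m}^{n-1}\Big(\gamma_j+\delta\frac{r_n}{r_j}\Big)\lesssim 3^{-m}\Big(\delta+\sum_{j\ge m}\gamma_j\Big).\qedhere
\]
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:freeze} and \ref{lem:match}}
For large $q$, define $n=n(q)$ by $r_{n+1}<\sqrt{\kappa_q}\le r_n$. Then
\begin{equation}\label{eq:grad}
r_n\|\nabla w_q\|_{L^1}\lesssim\eps_q .
\end{equation}
As in \cite{Pap}, we compare velocity fields through their stream functions. Integration by parts and Lemma~\ref{lem:reg} give
\[
\Big|\iint w_q(v-v_n)\cdot\nabla\varphi\Big|=\Big|\iint(\Psi-\Psi_n)\nabla^\perp w_q\cdot\nabla\varphi\Big|\lesssim r_n^2\|\nabla w_q\|_{L^1}\|\nabla\varphi\|_{L^\infty}.
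\]
So \eqref{eq:nd} implies
\begin{equation}\label{eq:ndn}
\Big|\iint w_q(\partial_t\varphi+v_n\cdot\nabla\varphi)\Big|\lesssim\eps_q\big(\|\varphi\|_{L^\infty}+r_n\|\nabla\varphi\|_{L^\infty}\big).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:freeze}]
Fix a smooth $\phi$ supported in the interior of $Q$ with $\fint_Q\phi=1$. For $K\in\K_n$ put $\phi_K=\phi\circ A_K^{-1}$ and $m_K(t)=\fint_Kw_q(t)\phi_K$. Use in \eqref{eq:ndn} the test function $\varphi=\sum_K\alpha_K(t)\phi_K$, where $\alpha_K\in C_c^1(J)$ and $|\alpha_K|\le1$. Since $|v_n|\lesssim r_n$ on the cells, \eqref{eq:grad} gives
\[
\Big|\iint w_q\,v_n\cdot\nabla\varphi\Big|=\Big|\iint\varphi\,v_n\cdot\nabla w_q\Big|\lesssim\eps_q .
\]
Therefore $|\sum_K|K|\int_J\alpha_K'm_K\,dt|\lesssim\eps_q$. Taking the supremum over the $\alpha_K$, we obtain
\[
\sum_{K\in\K_n}|K|\operatorname{Var}_J(m_K)\lesssim\eps_q ,
\]
where $\operatorname{Var}_J$ is the essential variation. Poincar\'e's inequality and \eqref{eq:grad} give $\sum_K\int_J\int_K|w_q-m_K|\lesssim\eps_q$. The cells cover $S$, so these two bounds prove the lemma.
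\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
In this proof, constants may depend on $\alpha$ and on $\sup_q\|w_q\|_{L^\infty}$. Put
\[
f_q=\int_J\alpha w_q\,dt,\qquad g_q=\int_J\alpha'w_q\,dt .
\]
Both sequences are bounded, and $f_q\rightharpoonup^*f$. Moreover $r_n\|\nabla f_q\|_{L^1}\to0$ by \eqref{eq:grad}, and $g_q\to0$ in $L^1(S)$ by Lemma~\ref{lem:freeze}.

Passing to the limit in \eqref{eq:nd} shows that $\diver(fv)$ is bounded. Hence $f$ is uniformly Lipschitz in time along almost every trajectory in $U\setminus S$. Let $f^-(h)$ be its limit at $p(h)$ along the incoming trajectory.

Fix $R\in\K_m$ and a small $\delta$, and let $\Gamma$ be the curve of Lemma~\ref{lem:curve} with $n=n(q)$. Let $\Omega_q$ be the region on its right. Outside $R$ this region coincides with a fixed half-plane $\Omega$. Let $\chi_q=\one_{\Omega_q}*\varrho_\epsilon$, where $\varrho_\epsilon$ is a standard mollifier supported in $B_\epsilon$. Then $0\le\chi_q\le1$ and $r_n|\nabla\chi_q|\lesssim1/\delta$. The component of $v_n$ along the left normal of a curve is the tangential derivative of $\Psi_n$. So, for bounded $\psi$ with compact support,
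\begin{equation}\label{eq:line}
\int\psi\,v_n\cdot\nabla\chi_q=-\int\varrho_\epsilon(z)\Big(\int_{\Gamma+z}\psi\,d\Psi_n\Big)dz .
\end{equation}
Let $\xi:\R^2\to[0,1]$ be a Lipschitz cutoff with $\xi=1$ on $R^+$, $\xi=0$ outside $R^{++}$ and $|\nabla\xi|\lesssim(\gamma_mr_m)^{-1}$. With $\varphi=\alpha\xi\chi_q$, \eqref{eq:ndn} gives
\begin{equation}\label{eq:three}
\int g_q\xi\chi_q+\int f_q\chi_q\,v_n\cdot\nabla\xi+\int f_q\xi\,v_n\cdot\nabla\chi_q\longrightarrow0\qquad\text{as }q\to\infty .
\end{equation}
We treat the three terms in turn, writing $s_m=t_m+\sum_{j\ge m}\gamma_j$.

\textbf{Step 1.} Since $g_q\to0$ in $L^1(S)$, \eqref{eq:area} shows that the first term is $O(3^{-m}s_m)+o(1)$.

\textbf{Step 2.} On $R^{++}\setminus R^+$ we have $v_n=v_m=v$, and $\chi_q\to\one_\Omega$ a.e. So the second term tends to $\int_\Omega f\,v_m\cdot\nabla\xi$. We compute this by the coarea formula along the level segments of $\Psi_m$ in $R^{++}$. They are uniformly transversal to the sides of $R$, so $\xi$ has variation $O(1)$ along each of them.

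The levels outside $I_R$ have measure $O(3^{-m}\gamma_m)$. For $h\in I_R$, the segment leaves $\Omega$ at a point of $R$. Thus only its entering part in $R^{++}\setminus R^+$ contributes, and along that part $\xi$ goes from $0$ to $1$. By Lemma~\ref{lem:levels}, this part lies on the incoming trajectory and $|f-f^-(h)|\lesssim t_m$ on it. Hence the second term tends to
\[
\int_{I_R}f^-(h)\,dh+O(3^{-m}s_m).
\]

\textbf{Step 3.} We apply \eqref{eq:line} with $\psi=f_q\xi$. By \eqref{eq:flux}, the contribution of $\Gamma'$ is $O(3^{-m}(\delta+s_m))$.

Let $K\in\K_n$ with $K\subset R$. For $|z|<\epsilon$ the segment $\Delta_K+z$ lies in $K$, where $\xi=1$ and $\Psi_n$ is affine. Along it $\Psi_n$ increases by $(1-\delta)|I_K|$. So $\Delta_K$ contributes $-(1-\delta)|I_K|\int f_q\pi_K$, where $\pi_K$ is a probability density on $K$ with $\pi_K\lesssim(\delta|K|)^{-1}$. By Poincar\'e's inequality, replacing every $\pi_K$ by $\one_K/|K|$ causes a total error $\lesssim\delta^{-1}r_n\|\nabla f_q\|_{L^1}\to0$. The diagonals therefore contribute $-(1-\delta)\int_Rf_q\rho_n+o(1)$. Since $\rho_n\to\rho$ in $L^1$, \eqref{eq:rho} shows that this tends to
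\[
-(1-\delta)\int_{I_R}f(p(h))\,dh .
\]

\textbf{Step 4.} Insert the three results in \eqref{eq:three}, and then let $\delta\to0$. We find
\[
\Big|\fint_{I_R}\big(f^-(h)-f(p(h))\big)\,dh\Big|\lesssim s_m\qquad\text{for all }m\text{ and all }R\in\K_m .
\]
As $s_m\to0$, Lebesgue's differentiation theorem gives $f^-=f\circ p$ a.e. For the outgoing trajectories, repeat the argument with $1-\chi_q$ in place of $\chi_q$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Part (i) was proved in Section~\ref{sec:absence}. We prove (ii) and (iii) together, with $u$ and $\I$ as in Section~\ref{sec:torus} and $\Pi$ the orthogonal projection onto $\I$. Data in $\I$ do not dissipate, by Lemma~\ref{lem:I}(ii).

\smallskip
\textbf{Part 1: every datum outside $\I$ dissipates.} Suppose that $\D_{\kappa_q}(\tin,1)\to0$ for some sequence $\kappa_q\to0$. Let $w$ be a weak$*$ limit point of $\arctan\theta_{\kappa_q}$ on $(0,1)\times\T^2$. By \eqref{eq:renorm}, $w$ is a weak solution of the transport equation with initial datum $\arctan\tin$. By Proposition~\ref{prop:rigid}, it is independent of time and belongs to $\I$. Hence $\arctan\tin=w\in\I$, and so $\tin\in\I$.

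\smallskip
\textbf{Part 2: relaxation.} We claim that
\begin{equation}\label{eq:relax}
\|P^{\kappa_q}_{T_q}\tin\|\to0\qquad\text{whenever }\tin\perp\I,\quad\kappa_q\to0,\quad T_q\to\infty .
\end{equation}
Since $\Pi$ is a conditional expectation, bounded functions are dense in $\I^\perp$. So we may assume $\tin\in L^\infty$. Set
\[
z_q(t)=(P_t^{\kappa_q})^*P^{\kappa_q}_{T_q}\tin .
\]
These functions are uniformly bounded and solve the advection-diffusion equation with velocity $-u$. For uniformly bounded solutions, Proposition~\ref{prop:rigid} applies with any $\beta\in C^2$.

By \eqref{E} and the pigeonhole principle, there are $\tau_q\in[0,T_q-2]$ such that the dissipation of $z_q$ on $(\tau_q,\tau_q+2)$ tends to zero. The differences
\[
y_q(t)=z_q(\tau_q+t+1)-z_q(\tau_q+t)
\]
solve the same equation, and their dissipation on $(0,1)$ tends to zero. Proposition~\ref{prop:rigid}(i), applied to $z_q(\tau_q+\cdot)$ on $(0,2)$, shows that $y_q\to0$ in $L^1((0,1)\times\Sigma)$. So every weak$*$ limit point of $y_q^2$ vanishes on $\Sigma$. By Proposition~\ref{prop:rigid}(ii) it vanishes everywhere, that is, $\int_0^1\|y_q\|^2dt\to0$. Since $\|y_q(t)\|$ is non-increasing,
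\[
\|z_q(T_q+1)-z_q(T_q)\|\to0 .
\]
By \eqref{E}, the dissipation of $z_q$ on $(T_q,T_q+1)$ tends to zero as well. By \eqref{eq:equi} and Proposition~\ref{prop:rigid}(ii), every weak limit point of $z_q(T_q)$ belongs to $\I$. Therefore
\[
\|P^{\kappa_q}_{T_q}\tin\|^2=\langle z_q(T_q),\tin\rangle\to0,
\]
which is \eqref{eq:relax}.

For a general datum, apply \eqref{eq:relax} to $\tin-\Pi\tin$ and Lemma~\ref{lem:I}(ii) to $\Pi\tin$. This gives the relaxation in (iii). In (ii), $\Pi\tin$ is the mean, which is an exact solution for every $\kappa$. Given $\eps>0$, \eqref{eq:relax} provides $\kappa_0,T_1>0$ such that $\|\theta_\kappa(t)-\Pi\tin\|\le\eps$ for $\kappa\le\kappa_0$ and $t\ge T_1$. For $\kappa\ge\kappa_0$, Poincar\'e's inequality gives $\|\theta_\kappa(t)-\Pi\tin\|\le e^{-4\pi^2\kappa_0t}\|\tin\|$. This completes the proof. \qed

\section{Proof of Theorem~\ref{thm:yaglom} about H\"older bounds on the scalar}\label{sec:yaglom}

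The proof rests on a chain rule for continuous functions. We obtain it by the reduction to level curves introduced in \cite{ABC14}; see also \cite{BG} for the chain rule problem in the plane.

\begin{lemma}\label{lem:chain}
Let $u\in L^\infty(\T^2;\R^2)$ be divergence-free. Let $f\in C^0(\T^2)$ satisfy $\diver(fu)=g\in L^\infty$. Then $\int_{\T^2}fg=0$.
\end{lemma}

\begin{proof}
Take smooth $\chi_i$ supported in small discs, with $\sum_i\chi_i^2=1$. Then $\sum_i\chi_if\diver(\chi_ifu)=fg$. So it suffices to prove the statement in $\R^2$, for $f$ with compact support and $u=\nabla^\perp H$ with $H$ Lipschitz and compactly supported.

Let $E_h=\{H=h\}$ and $\tau=u/|u|$. Disintegrate $g\Leb^2=\int\mu_h\,d(\Leb^1+m)(h)$, where $m\perp\Leb^1$ and each $\mu_h$ is a finite signed measure on $E_h$. Test the equation with $\varphi\,\psi(H)$, for $\varphi$ in a countable dense subset of $C_c^1(\R^2)$ and $\psi\in C^1(\R)$. By the coarea formula, $\mu_h=0$ for $m$-a.e.\ $h$, and for $\Leb^1$-a.e.\ $h$
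\begin{equation}\label{eq:level}
\int_{E_h}f\,\tau\cdot\nabla\varphi\,d\Haus^1=-\int_{E_h}\varphi\,d\mu_h\qquad\text{for all }\varphi\in C_c^1(\R^2).
\end{equation}
Fix such an $h\ne0$ for which Theorem~\ref{thm:ABC}(ii) holds, and let $C$ be one of the closed curves in $E_h$. As a component of a compact set, $C$ is a decreasing intersection of relatively open and closed subsets of $E_h$. Multiply $\varphi$ by a cutoff equal to $1$ near such a subset and to $0$ near the rest of $E_h$, and pass to the limit. This shows that \eqref{eq:level} holds with $C$ in place of $E_h$. Summing over the curves, we see that $\mu_h$ is concentrated on their union.

Taking $\varphi=1$ near $C$ gives $\mu_h(C)=0$. So $\mu_h|_C$ is the derivative along $C$ of a function $F$ of bounded variation, and the measure $(f-F)\tau\Haus^1|_C$ is divergence-free. It is therefore the rotated gradient of a function that is constant on each of the two components of $\R^2\setminus C$. Such measures form a one-dimensional space, which contains $\tau\Haus^1|_C$. Hence $f-F$ is a.e.\ constant on $C$.

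Thus $f$ is a \emph{continuous} function of bounded variation on $C$, with $df=\mu_h|_C$. It follows that $\int_Cf\,d\mu_h=\frac12\oint_Cd(f^2)=0$. Summing over $C$ and integrating in $h$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:yaglom}]
It suffices to prove the claim along a subsequence of any given subsequence. By \eqref{eq:equi}, we may assume that $\theta_{\kappa_q}$ converges in $C([0,T];L^2_{\rm weak})$ to a bounded solution $\theta$ of the transport equation. The spatial mollifications at a fixed scale $\ell$ then converge uniformly. They differ from $\theta_{\kappa_q}$ by $O(\ell^\beta)$ in $L^1_tC^0_x$. Hence $\theta_{\kappa_q}\to\theta$ in $L^1_tC^0_x$, and we may assume that $\theta_{\kappa_q}(t)\to\theta(t)$ uniformly for a.e.\ $t$.

Let $\theta^\sigma$ be a mollification of $\theta$ in time at scale $\sigma$. For $t\in(\sigma,T-\sigma)$, the function $\theta^\sigma(t)$ is continuous and $\diver(\theta^\sigma u)=-\partial_t\theta^\sigma$ is bounded. By Lemma~\ref{lem:chain}, $\|\theta^\sigma(t)\|$ is constant. So $\|\theta(t)\|$ is a.e.\ equal to a constant, which is at least $\|\tin\|$ by weak continuity at $t=0$. By \eqref{E} and monotonicity in $t$, we get $\D_{\kappa_q}(\tin,t)\to0$ for every $t<T$.

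Finally, the semigroup property gives
\[
\D_\kappa(\tin,T)-\D_\kappa(\tin,T-s)\le2\|\tin\|\,\|P_s^\kappa\tin-\tin\| .
\]
By \eqref{eq:slow} and density, the right-hand side tends to zero as $s\to0$, uniformly in $\kappa\le1$. Hence $\D_{\kappa_q}(\tin,T)\to0$.
\end{proof}

\begin{thebibliography}{BBDM26}

\bibitem[ABC13]{ABC13} G. Alberti, S. Bianchini and G. Crippa, \emph{Structure of level sets and Sard-type properties of Lipschitz maps}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{12} (2013), 863--902.

\bibitem[ABC14]{ABC14} G. Alberti, S. Bianchini and G. Crippa, \emph{A uniqueness result for the continuity equation in two dimensions}, J. Eur. Math. Soc. \textbf{16} (2014), 201--234.

\bibitem[AV23]{AV} S. Armstrong and V. Vicol, \emph{Anomalous diffusion by fractal homogenization}, arXiv:2305.05048.

\bibitem[BBDM26]{BBDM} M. Bagnara, D. W. Boutros, C. De Lellis and S. Mayboroda, \emph{Regularity thresholds for anomalous dissipation and related phenomena in passive scalars}, arXiv:2603.11466.

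\bibitem[BG16]{BG} S. Bianchini and N. A. Gusev, \emph{Steady nearly incompressible vector fields in two-dimension: chain rule and renormalization}, Arch. Ration. Mech. Anal. \textbf{222} (2016).

\bibitem[BSW26]{BSW} J. Burczak, L. Sz\'ekelyhidi, Jr. and B. Wu, \emph{Scalar anomalous dissipation and optimal regularity via iterated homogenization}, arXiv:2604.13912.

\bibitem[CCS23]{CCS} M. Colombo, G. Crippa and M. Sorella, \emph{Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence}, Ann. PDE \textbf{9} (2023); arXiv:2207.06833.

\bibitem[DEIJ22]{DEIJ} T. D. Drivas, T. M. Elgindi, G. Iyer and I.-J. Jeong, \emph{Anomalous dissipation in passive scalar transport}, Arch. Ration. Mech. Anal. \textbf{243} (2022); arXiv:1911.03271.

\bibitem[EL24]{EL} T. M. Elgindi and K. Liss, \emph{Norm growth, non-uniqueness, and anomalous dissipation in passive scalars}, Arch. Ration. Mech. Anal. \textbf{248} (2024); arXiv:2309.08576.

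\bibitem[HCR25]{HCR} E. Hess-Childs and K. Rowan, \emph{A universal total anomalous dissipator}, preprint, 2025.

\bibitem[JS24]{JS} C. J. P. Johansson and M. Sorella, \emph{Anomalous dissipation via spontaneous stochasticity with a two-dimensional autonomous velocity field}, arXiv:2409.03599.

\bibitem[LLT26]{LLT} K. L. Liss, K. Luan and C. Tan, \emph{Sharpness of the Osgood threshold for anomalous dissipation and non-uniqueness in passive scalar transport}, arXiv:2611.24784.

\bibitem[Pap26]{Pap} U. Pappalettera, \emph{Failure of the weak Sard property without anomalous dissipation}, arXiv:2607.27044.

\bibitem[Pea90]{Pea} G. Peano, \emph{Sur une courbe, qui remplit toute une aire plane}, Math. Ann. \textbf{36} (1890), 157--160.

\bibitem[Row24]{Row} K. Rowan, \emph{On anomalous diffusion in the Kraichnan model and correlated-in-time variants}, Arch. Ration. Mech. Anal. \textbf{248} (2024).

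\bibitem[Whi35]{Whi} H. Whitney, \emph{A function not constant on a connected set of critical points}, Duke Math. J. \textbf{1} (1935), 514--517.

\end{thebibliography}

\end{document}
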